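\documentclass[12pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tN}{\widetilde N}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Cor}{Cor}

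\title{Exponential mixing and ergodicity of geodesic flows on non-compact manifolds of pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the geodesic flow, with its Liouville measure, on an arbitrary complete manifold of pinched negative curvature with bounded curvature derivatives. We prove that (i) correlations decay at a uniform exponential rate if and only if the Laplacian has a spectral gap, the rate being comparable to the gap, and (ii) the flow is ergodic if and only if Brownian motion is recurrent. In particular, the geodesic flow of every such manifold of finite volume is exponentially mixing, and the Hopf--Tsuji--Sullivan criterion holds for the Liouville measure in variable curvature. The proof combines a Lasota--Yorke identity with an equicontinuity estimate on a bundle of two-norm spaces. It needs neither a Markov coding nor quasi-compactness of a transfer operator.
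\end{abstract}

\section{Introduction}

Let $M$ be a complete, connected Riemannian manifold of negative curvature, let $\varphi_t$ be the geodesic flow on its unit tangent bundle $N$, and let $m$ be the Liouville measure. If the curvature is constant, the statistical behaviour of $\varphi_t$ is governed by the Laplacian of $M$. The theorem of Hopf, Tsuji and Sullivan \cite{Hopf,Sullivan} says that $\varphi_t$ is ergodic exactly when $M$ is \emph{parabolic}, that is, when Brownian motion on $M$ is recurrent. The work of Moore and Ratner \cite{Moore,Ratner} turns a spectral gap for the Laplacian into exponential decay of correlations. Neither result requires $M$ to be compact, but both use the symmetries of hyperbolic space.

In variable curvature there is no exact relation between the flow and the Laplacian, and the methods are dynamical. For closed manifolds, exponential mixing was proved by Dolgopyat \cite{Dolgopyat} in dimension two and by Liverani \cite{Liverani} in all dimensions; see also \cite{Tsujii}. These proofs analyse the spectrum of a transfer operator, and they rely on the compactness of $M$. Two questions therefore remain. On which non-compact manifolds is the flow exponentially mixing, and is finite volume enough? On which manifolds of infinite volume is it ergodic?

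Both questions have partial answers. Guedes Bonthonneau and Weich \cite{GBW} constructed Ruelle--Pollicott resonances for manifolds whose cusps have constant curvature. Exponential mixing is known for certain incomplete surfaces of Weil--Petersson type \cite{BMMW}. In constant curvature it is also known for the Bowen--Margulis--Sullivan measure of geometrically finite manifolds \cite{LiPan}, and uniformly over congruence covers of convex cocompact surfaces \cite{OhWinter}. As for ergodicity, Kaimanovich \cite{Kaimanovich} proved that parabolicity is equivalent to ergodicity of the \emph{harmonic} invariant measure, which in general is singular with respect to $m$. For Bowen--Margulis and Gibbs measures, ergodicity is equivalent to the divergence of a Poincar\'e series \cite{Roblin,PPS}. This criterion does not decide for which manifolds the series diverges. Covers of closed manifolds have been treated when the deck group is abelian \cite{Rees,Guivarch} or nilpotent \cite{Hamenstadt}, and the role of amenability is understood \cite{Stadlbauer,DougallSharp}. To our knowledge the two questions have remained open, the first even for general manifolds of finite volume and the second even for general regular covers.

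We answer both under the following standing assumption: $M$ has dimension $n\ge2$, its sectional curvatures are at most $-1$, and its curvature tensor satisfies
\begin{equation}\label{eq:standing}
 |\nabla^j R|\le\Lambda,\qquad 0\le j\le 3 .
\end{equation}
Nothing is assumed about the volume, the topology or the injectivity radius. Let $\lambda(M)$ be the bottom of the spectrum of the Laplacian on $L^2(M)$ if $\vol M=\infty$, and on the functions of mean zero if $\vol M<\infty$. The precise forms of our results are Theorems \ref{thm:mixing} and \ref{thm:hts}.

\begin{mainthm}\label{thmA}
Correlations of H\"older observables decay at least as fast as $Ce^{-c\min\{\lambda(M),1\}t}$, where $C,c>0$ depend only on $n$, $\Lambda$ and the H\"older exponent. Conversely, uniform exponential decay implies $\lambda(M)>0$. In particular, if $M$ has finite volume then its geodesic flow is exponentially mixing.
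\end{mainthm}

\begin{mainthm}\label{thmB}
If $M$ is parabolic then its geodesic flow is conservative and ergodic with respect to the Liouville measure. Otherwise the flow is completely dissipative and not ergodic. In particular, the geodesic flow of an infinite regular cover of a closed negatively curved manifold is ergodic if and only if the deck group is virtually $\Z$ or virtually $\Z^2$.
\end{mainthm}

Our argument has a parallel in the work of Crimmins \cite{Crimmins} on the stability of Oseledets splittings for operator cocycles. The two-norm method of \cite{KL,BKL} is ordinarily a route to spectral information, which is of no help for a cocycle. Crimmins showed that the method does not need it. It can be run on a bundle of two-norm (Saks) spaces over an arbitrary base, provided that two estimates hold uniformly over the base. One is a Lasota--Yorke inequality. The other is an equicontinuity inequality: for each $\eta>0$, the quantity of interest is at most $\eta$ times a strong norm plus $C_\eta$ times a weak one. A non-compact manifold poses the same difficulty as a cocycle, since a geodesic keeps meeting new geometry, and our proof uses two estimates of a similar form. The base is $N$, and the fibre over $v$ is the space of functions on a product chart at $v$. We do not invoke the stability theorem of \cite{Crimmins}, as there is no nearby reference system. Our analogue of the Lasota--Yorke inequality is an identity, which produces a Lyapunov function. The equicontinuity inequality then shows that this function dissipates at least as fast as a Dirichlet energy on $M$.

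Several other ingredients have precedents. An operator that is rescaled by the flow, and the resulting Lyapunov function, appear in the work of Misra, Prigogine and Courbage on $K$-flows \cite{MPC}. The cancellation we extract from the contact structure is that of \cite{KatokBurns,Liverani}, and we state it as an uncertainty inequality in the manner of Dyatlov and Zahl \cite{DZ}. Our local estimate is a quantitative form of Hopf's argument for mixing \cite{Babillot}, and the resolvent estimates are in the spirit of Kipnis and Varadhan \cite{KV}. The new step is the Poincar\'e inequality of Theorem \ref{thm:poincare}. We treat only the Liouville measure, our constants are not explicit, and we have not tried to minimise the number of derivatives in \eqref{eq:standing}.

Section \ref{sec:prelim} collects the geometric facts we need, and Section \ref{sec:poincare} proves the Poincar\'e inequality. Theorems \ref{thmA} and \ref{thmB} are deduced from it in Sections \ref{sec:mixing} and \ref{sec:hts}. The appendix contains two proofs postponed from Section \ref{sec:prelim}.

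\section{Preliminaries}\label{sec:prelim}

Fix $\kappa\in(0,1]$. The letters $C,c$ denote positive constants depending only on $n$, $\Lambda$ and $\kappa$; any further dependence is shown by a subscript. Write $M=\Gamma\backslash\tM$, where $\tM$ is the universal cover, and let $\tN$ be the unit tangent bundle of $\tM$. We give $N$ and $\tN$ the Sasaki metric, denote the footpoint map by $\pi$, and normalise $m$ so that $\pi_*m=\vol$. Functions on $M$ are regarded as functions on $N$, and functions on $N$ as $\Gamma$-invariant functions on $\tN$. They are real valued, and $\norm{\cdot}$, $\ip\cdot\cdot$ refer to $L^2(N,m)$. The operators $U_tf=f\circ\varphi_t$ form an orthogonal group, whose generator we call $X$.

All local estimates are made in $\tN$, where the measure of a ball of radius $r$ lies between $c_r$ and $C_r$. They descend to $N$ through the unfolding identity
\begin{equation}\label{eq:unfold}
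 \int_N\int_{\tN}K(v,z)\,dm(z)\,dm(v)=\int_N\int_{\tN}K(z,v)\,dm(z)\,dm(v),
\end{equation}
valid for every $K\ge0$ invariant under the diagonal action of $\Gamma$. This is why the injectivity radius plays no role.

\begin{definition}
For $f:N\to\R$, let $\norm f_\kappa$ be the infimum of $\norm G$ over all $G:N\to[0,\infty]$ such that
\[
 |f(z)|\le G(z)\quad\text{and}\quad |f(z)-f(z')|\le d(z,z')^\kappa\,\big(G(z)+G(z')\big)\qquad\text{for all }z,z'\in N.
\]
\end{definition}

This norm is finite for compactly supported $\kappa$-H\"older functions. If $\vol M<\infty$ then $\norm f_\kappa\le(\vol M)^{1/2}\norm f_{C^\kappa}$.

\subsection{Product charts}

Under \eqref{eq:standing} the flow on $\tN$ is uniformly $C^2$ over bounded times and uniformly Anosov. The bundles $E^u$ and $E^s$ are uniformly transverse and uniformly H\"older, and their sum is the kernel of the invariant contact form. Two vectors lie on the same weak stable (resp.\ unstable) leaf exactly when their geodesics have the same forward (resp.\ backward) endpoint.

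Let $B$ be a small closed ball about $0$ in $\R^{n-1}$. We write $dp$, $dq$ for Lebesgue measure normalised so that $B$ has mass one. For $v\in\tN$ choose uniformly $C^2$ embeddings $\mathbf u_v:B\to W^u(v)$ and $\mathbf s_v:B\to W^s(v)$ into the strong leaves, which send $0$ to $v$ and have isometric derivative there. We make this choice measurably and $\Gamma$-equivariantly. For $p,q\in B$ define a point $[p,q]_v$ and a number $\Delta_v(p,q)$ by
\[
 [p,q]_v\in W^u(\mathbf s_v(q)),\qquad \varphi_{\Delta_v(p,q)}[p,q]_v\in W^s(\mathbf u_v(p)).
\]
Thus $p$ records the forward endpoint, $q$ records the backward endpoint, and $\Delta_v(p,0)=\Delta_v(0,q)=0$. Put
\[
 \Theta_v(p,q,s)=\varphi_s[p,q]_v,\qquad \Omega_L=B\times B\times[-L,L].
\]
The map $\Theta_v$ is injective on $B\times B\times\R$. A strong unstable leaf meets its image in at most one \emph{unstable plaque} $\{\Theta_v(p,q,s):p\in B\}$, which we say has height $s$. The \emph{stable plaques} of height $\sigma$ are the sets $\{\Theta_v(p,q,\sigma+\Delta_v(p,q)):q\in B\}$.

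\begin{proposition}\label{prop:charts}
There are $\alpha\in(0,1]$, $r_0>0$ and a radius for $B$, depending only on $n$ and $\Lambda$, such that $E^u,E^s$ are $\alpha$-H\"older and the following hold for every $v$ and every choice of $\mathbf u_v,\mathbf s_v$.
\begin{enumerate}
\item[(i)] The restriction of $\Theta_v$ to $\Omega_3$ and its inverse are $\alpha$-H\"older with constant $C$, and $\Theta_v(\Omega_1)$ contains the ball of radius $r_0$ about $v$.
\item[(ii)] $\norm{\Delta_v}_{C^\alpha}\le C$ and $|\Delta_v|\le1/10$.
\item[(iii)] $\Theta_v^*m=\rho_v(p,q)\,dp\,dq\,ds$, where $\norm{\log\rho_v}_{C^\alpha}\le C$.
\item[(iv)] An unstable plaque of height $s\le3$ has diameter at most $Ce^{s}$ in its leaf. A stable plaque of height $\sigma\ge-3$ has diameter at most $Ce^{-\sigma}$.
\end{enumerate}
\end{proposition}

This is the standard local product structure of an Anosov flow. Item (iii) expresses the absolute continuity of the holonomies and the H\"older continuity of their Jacobians. The proofs use only uniform hyperbolicity and uniform $C^2$ bounds. See \cite[Appendix]{Ballmann} for closed manifolds, and \cite[Chapter 7]{PPS} for non-compact manifolds with pinched curvature and bounded curvature derivatives.

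By (i), (iii) and \eqref{eq:unfold}, every $G\ge0$ on $N$ satisfies
\begin{equation}\label{eq:slab}
 \int_N\int_a^{a+1}\!\!\iint G(\Theta_v(p,q,s))\,dp\,dq\,ds\,dm(v)\le C\int_NG\,dm
\end{equation}
when $a=0$. Replacing $G$ by $G\circ\varphi_a$ gives \eqref{eq:slab} for every $a\in\R$, with the same constant.

The contact structure enters only through the next estimate, which is proved in Appendix \ref{app:fup}.

\begin{proposition}\label{prop:fup}
There is $\beta\in(0,1]$, depending only on $n$ and $\Lambda$, such that for all $v\in\tN$, $\tau\in\R$ and complex valued $a,b\in L^2(B)$,
\begin{equation}\label{eq:fup}
 \Big|\iint e^{i\tau\Delta_v(p,q)}a(p)b(q)\,dp\,dq\Big|\le C(1+|\tau|)^{-\beta}\norm a_{L^2}\norm b_{L^2}.
\end{equation}
\end{proposition}

\subsection{Energy at unit scale}

For $g\in L^2(N)$ and $r>0$ let
\[
 \cV_r(g)=\int_N\int_{\{z'\in\tN\,:\,d(z,z')\le r\}}|g(z)-g(z')|^2\,dm(z')\,dm(z),\qquad \cV=\cV_1.
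\]
By \eqref{eq:unfold}, $\cV(g)\le C\norm g^2$. To compare $\cV$ with the Dirichlet energy of $M$, fix a smooth $\zeta:[0,\infty)\to[0,1]$ which equals $1$ near $0$ and vanishes on $[1,\infty)$, and set
\[
 Pg(x)=\int_{\tN}\mathbf k(x,\pi z)\,g(z)\,dm(z),\qquad \mathbf k(x,y)=\frac{\zeta(d(x,y))}{\int_{\tM}\zeta(d(x,y'))\,dy'}.
\]
Then $Pg$ is a smooth function on $M$. The following lemma is proved in Appendix \ref{app:energy}.

\begin{lemma}\label{lem:energy}
Let $g\in L^2(N)$ and $u\in H^1(M)$. Then:
\begin{enumerate}
\item[(a)] $\cV_{r'}(g)\le C_{r,r'}\cV_r(g)$ for all $r,r'>0$.
\item[(b)] $Pg\in H^1(M)$ and $\norm{g-Pg}^2+\norm{\nabla Pg}^2\le C\cV(g)$.
\item[(c)] $\cV(u)\le C\norm{\nabla u}^2$, $\norm{Pu}_\kappa\le C\norm u$ and $\norm{XPu}_\kappa\le C\norm{\nabla u}$.
\end{enumerate}
\end{lemma}

\section{A two-norm Poincar\'e inequality for the geodesic flow}\label{sec:poincare}

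Set
\[
 \gamma=\beta/4,\qquad \theta=\tfrac12\min\{\kappa,\alpha^2\gamma\},
\]
and write $g_v=g\circ\Theta_v$. We measure oscillation along the two foliations as follows.

\begin{definition}
For $g,h\in L^2(N)$ and an interval $I\subseteq\R$ let
\begin{align*}
 \cE_I(g)&=\int_N\int_I e^{-2\theta s}\iiint|g_v(p,q,s)-g_v(p',q,s)|^2\,dp\,dp'\,dq\,ds\,dm(v),\\
 \cS(h)^2&=\int_N\int_{-5/2}^{5/2}\iiint\big|h_v(p,q,\sigma+\Delta_v(p,q))-h_v(p,q',\sigma+\Delta_v(p,q'))\big|^2\,dp\,dq\,dq'\,d\sigma\,dm(v).
\end{align*}
We call $\cE=\cE_\R$ the \emph{unstable energy} and $\cS$ the \emph{stable oscillation}.
\end{definition}

Lemma \ref{lem:ly} below shows that $\cE$ is the quadratic form of a self-adjoint operator $\cL\ge0$. Put $A=(1+\cL)^{-1}$. This operator smooths along unstable leaves, and it is characterised by
\begin{equation}\label{eq:A}
 \ip hw=\ip{Ah}w+\cE(Ah,w)\qquad\text{whenever }h,w\in L^2(N),\ \cE(w)<\infty .
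\end{equation}

\begin{theorem}\label{thm:poincare}
For every $h\in L^2(N)$,
\[
 \cV(Ah)\le C\big(\cE(Ah)+\cS(h)^2\big).
\]
\end{theorem}

To explain the proof, write $h=g+k$ with $g=Ah$. If the right side vanished, then $g$ would equal $h$ and would be constant along both foliations, hence constant. The obstacle to making this quantitative is that $\cE(g)$ does not control $k$ in $L^2$. It controls $k$ only against test functions with some regularity along unstable leaves. After recording the properties of $\cE$ in Section \ref{sec:ly}, we show in Section \ref{sec:local} that this weak control suffices in each chart. In Section \ref{sec:remainder} we bound the weak norms of $k$, and in Section \ref{sec:complete} we integrate over the base.

\subsection{The Lasota--Yorke identity}\label{sec:ly}

\begin{lemma}\label{lem:ly}
\begin{enumerate}
\item[(a)] If $\norm f_\kappa<\infty$ then $\cE(f)\le C\norm f_\kappa^2$, and $\cS(U_tf)\le Ce^{-\kappa t}\norm f_\kappa$ for $t\ge0$.
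\item[(b)] The form $\cE$ is closed and densely defined. If $0\le h\le1$ then $0\le Ah\le 1$.
\item[(c)] $\cE(U_tg)=e^{2\theta t}\cE(g)$ for all $t\in\R$, and for every $h\in L^2(N)$,
\begin{equation}\label{eq:lyap}
 \frac{d}{dt}\ip{U_th}{AU_th}=-2\theta\,\cE(AU_th).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Proposition \ref{prop:charts}(iv) and \eqref{eq:slab} give
\[
 \cE_{[a,a+1]}(f)\le Ce^{-2\theta a}\min\{1,e^{2\kappa a}\}\norm f_\kappa^2 .
\]
This is summable over $a\in\Z$ because $0<\theta<\kappa$. Since $(U_tf)_v(p,q,s)=f_v(p,q,s+t)$, the same two facts, applied to stable plaques of height $\sigma+t$, give the bound on $\cS(U_tf)$.

(b) By \eqref{eq:slab} each $\cE_{[-L,L]}$ is continuous on $L^2(N)$. Their supremum $\cE$ is therefore lower semicontinuous, that is, closed. Its domain is dense by (a). Composition with a $1$-Lipschitz function does not increase $\cE$, so its resolvent is Markovian \cite[Theorem 1.4.1]{FOT}.

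(c) The first identity is the substitution $s\mapsto s+t$. It says that $U_{-t}\cL U_t=e^{2\theta t}\cL$, whence $\ip{U_th}{AU_th}=\ip h{(1+e^{2\theta t}\cL)^{-1}h}$. By the functional calculus, the derivative of this function is $-2\theta\ip{U_th}{\cL(1+\cL)^{-2}U_th}$, which is \eqref{eq:lyap}.
\end{proof}

\begin{remark}
For the strong norm $\norm g_+=(\norm g^2+\cE(g))^{1/2}$, part (c) gives the familiar Lasota--Yorke inequality $\norm{U_{-t}g}_+\le e^{-\theta t}\norm g_++\norm g$ for the transfer operator. The strong unit ball is not compact in $L^2$, so no spectral conclusion follows. We use \eqref{eq:lyap} instead.
\end{remark}

\subsection{Equicontinuity in a single chart}\label{sec:local}

Let $\mathcal D$ be the set of functions $\Delta$ on $B\times B$ which vanish when $p=0$ or $q=0$, and which satisfy Proposition \ref{prop:charts}(ii) and \eqref{eq:fup} with the constants appearing there. This set contains every $\Delta_v$, does not depend on $M$, and is compact in the uniform topology. By \eqref{eq:fup} it does not contain $0$.

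Given $\Delta\in\mathcal D$ and $g\in L^2(\Omega_3)$, put $\var_L(g)=\inf_{b\in\R}\norm{g-b}_{L^2(\Omega_L)}$ and
\begin{align*}
 \osc_u(g)^2&=\int_{-3}^3\iiint|g(p,q,s)-g(p',q,s)|^2\,dp\,dp'\,dq\,ds,\\
 \osc_s(g)^2&=\int_{-5/2}^{5/2}\iiint|g(p,q,\sigma+\Delta(p,q))-g(p,q',\sigma+\Delta(p,q'))|^2\,dp\,dq\,dq'\,d\sigma.
\end{align*}
A \emph{test function} is a measurable $w$ on $\Omega_3$ which vanishes for $p\in\partial B$ and satisfies
\[
 \norm w_u^2:=\iint\norm{w(\cdot,q,s)}_{C^\alpha(B)}^2\,dq\,ds<\infty .
\]
For such $w$ set $[w]=\norm w_{L^2}^{1-\gamma}\norm w_u^\gamma$, and note that $\norm w_{L^2}\le[w]$. The weak norm of $k\in L^2(\Omega_3)$ is
\[
 |k|_*=\sup\Big\{\int_{\Omega_3}kw\ :\ w\text{ is a test function and }[w]\le1\Big\}\le\norm k_{L^2(\Omega_3)} .
\]
The next estimate is the counterpart of the equicontinuity inequality of \cite{Crimmins}.

\begin{proposition}\label{prop:local}
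For every $\eta>0$ there is $C_\eta$ such that, for all $\Delta\in\mathcal D$ and $g,k\in L^2(\Omega_3)$,
\[
 \var_1(g)\le\eta\var_3(g)+C_\eta\big(\osc_u(g)+\osc_s(g+k)+|k|_*\big).
\]
\end{proposition}

Fix a Lipschitz function $\chi\ge0$ on $B$ which vanishes on $\partial B$ and has integral one. For $w\in L^2(B\times B\times\R)$ define
\begin{align*}
 Ew(q,s)&=\int\chi(p)\,w(p,q,s)\,dp,\\
 Tw(q,s)&=\iint\chi(p)\,w\big(p,q',s-\Delta(p,q)+\Delta(p,q')\big)\,dq'\,dp .
\end{align*}
Thus $E$ averages over unstable plaques, while $T$ averages first over stable and then over unstable plaques. Functions on $\Omega_3$ are extended by zero, and functions of $(q,s)$ are regarded as functions of $(p,q,s)$.

\begin{lemma}\label{lem:T}
For $\Delta\in\mathcal D$ and $k\in L^2(\Omega_3)$ we have
\[
 \norm{Ek}_{L^2(\Omega_2)}+\norm{Tk}_{L^2(\Omega_2)}\le C|k|_* .
\]
Moreover, the functions $Tg$, with $\Delta\in\mathcal D$ and $\norm g_{L^2(\Omega_3)}\le1$, form a relatively compact subset of $L^2(\Omega_2)$.
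\end{lemma}

\begin{proof}
Let $b\in L^2(B\times[-2,2])$ have norm one. Then $E^*b=\chi(p)b(q,s)$ is a test function with $[E^*b]\le C$, which gives the bound on $Ek$.

After a Fourier transform in $s$, the operator $T$ acts at frequency $\tau$ by
\[
 \widehat w\longmapsto\int e^{-i\tau\Delta(p,q)}\chi(p)\Big(\int e^{i\tau\Delta(p,q')}\,\widehat w(p,q',\tau)\,dq'\Big)dp .
\]
By \eqref{eq:fup} this map has norm at most $C(1+|\tau|)^{-\beta}$. Let $\varrho_0$ be a smooth probability density supported in $[-1/10,1/10]$, and for $j\ge1$ let $\varrho_j(s)=2^j\varrho_0(2^js)-2^{j-1}\varrho_0(2^{j-1}s)$. Let $T_j$ be $T$ followed by convolution with $\varrho_j$ in $s$. Since $|\widehat\varrho_j(\tau)|\le C\min\{1,2^{-j}(1+|\tau|)\}$ and $\beta\le1$, Plancherel's theorem yields
\begin{equation}\label{eq:Tj}
 \norm{T_j}_{L^2\to L^2}\le C2^{-\beta j},\qquad T=\sum_{j\ge0}T_j .
\end{equation}
On the other hand, $T_j$ has the integral kernel
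\[
 \chi(p)\,\varrho_j\big(s-s'-\Delta(p,q)+\Delta(p,q')\big),
\]
whose $C^\alpha$ norm in all variables is at most $C4^j$. Hence $T_j^*b$ is a test function with $\norm{T_j^*b}_u\le C4^j$. As $\gamma=\beta/4\le1/4$,
\[
 [T_j^*b]\le C2^{-\beta(1-\gamma)j+2\gamma j}\le C2^{-\beta j/4}.
\]
Summing over $j$ gives the bound on $Tk$. Finally, for fixed $j$ the functions $T_jg$ are bounded in $C^\alpha$, uniformly in $\Delta$ and $g$. Compactness now follows from \eqref{eq:Tj} and the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proof}[The proof of Proposition \ref{prop:local}]
With $h=g+k$ we have
\[
 g-Tg=(g-Eg)+(Eh-Th)-Ek+Tk .
\]
By the Cauchy--Schwarz inequality, the first two terms are bounded in $L^2(\Omega_2)$ by $C\osc_u(g)$ and $C\osc_s(h)$. Lemma \ref{lem:T} therefore gives
\begin{equation}\label{eq:fixed}
 \norm{g-Tg}_{L^2(\Omega_2)}\le C\big(\osc_u(g)+\osc_s(h)+|k|_*\big).
\end{equation}

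Suppose the proposition fails for some $\eta$. After subtracting constants and rescaling, we obtain $\Delta_i\in\mathcal D$ and $h_i=g_i+k_i$ with
\[
 \norm{g_i}_{L^2(\Omega_3)}=1,\qquad \var_1(g_i)\ge\eta,\qquad \osc_u(g_i)+\osc_s(h_i)+|k_i|_*\to0 .
\]
By \eqref{eq:fixed} and Lemma \ref{lem:T}, we may assume that $g_i$ converges in $L^2(\Omega_2)$ to a function $g=g(q,s)$, and $\var_1(g)\ge\eta$. We may also assume that $\Delta_i\to\Delta\in\mathcal D$ uniformly. We will show that $g$ is constant on $\Omega_1$, which is a contradiction.

Let $\psi(p,q,\sigma)$ be Lipschitz, vanish for $p\in\partial B$ and for $|\sigma|\ge1.5$, and satisfy $\int\psi\,dq=0$. The test functions $w_i(p,q,s)=\psi(p,q,s-\Delta_i(p,q))$ have $[w_i]\le C_\psi$ and integrate to zero over stable plaques. Hence
\[
 \Big|\int g_iw_i\Big|\le\Big|\int h_iw_i\Big|+\Big|\int k_iw_i\Big|\le C_\psi\big(\osc_s(h_i)+|k_i|_*\big)\to0 .
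\]
In the limit, $g(q,\sigma+\Delta(p,q))$ is orthogonal to every such $\psi$. So there is $a\in L^2$ with
\begin{equation}\label{eq:both}
 g(q,\sigma+\Delta(p,q))=a(p,\sigma)\qquad\text{for almost all }p,q\text{ and }|\sigma|\le1.5 .
\end{equation}
Mollify $g$ and $a$ in the last variable, at a scale smaller than $0.1$. Then \eqref{eq:both} persists for $|\sigma|\le1.4$, and it suffices to prove that the mollified $g$ is constant. Averaging \eqref{eq:both} over $q$ shows that $a$ has a continuous version. Averaging the identity $g(q,s)=a(p,s-\Delta(p,q))$ over $p$ shows the same for $g$ on $|s|\le1.3$, where this identity then holds at every point. Taking $p=0$, we find that $g(q,s)=g_0(s)$ for a smooth function $g_0$. Taking $q=0$, we find that $a(p,s)=g_0(s)$. Therefore
\[
 g_0(s)=g_0(s-\Delta(p,q))\qquad\text{for all }p,q\text{ and }|s|\le1.2 .
\]
The range of $\Delta$ is a non-degenerate interval containing $0$, so $g_0'=0$ on $[-1,1]$.
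\end{proof}

\subsection{The weak norm of the remainder}\label{sec:remainder}

\begin{proposition}\label{prop:remainder}
If $h\in L^2(N)$, $g=Ah$ and $k=h-g$, then $\int_N|k_v|_*^2\,dm(v)\le C\cE(g)$.
\end{proposition}

\begin{proof}
Call the integral $J$. It is finite by \eqref{eq:slab}. Since subsets of $L^2$ are separable, the supremum defining $|\cdot|_*$ may be taken over a fixed countable family. We can therefore choose test functions $w_v$, measurably and $\Gamma$-invariantly in $v$, with
\[
 [w_v]\le|k_v|_*\qquad\text{and}\qquad\int k_vw_v\ge\tfrac12|k_v|_*^2 .
\]
Let $W_v=(w_v/\rho_v)\circ\Theta_v^{-1}$, extended by zero to $\tN$, and put $W=\int_{\tN}W_v\,dm(v)$. This function is $\Gamma$-invariant. For a given $z$, the set of $v$ with $W_v(z)\ne0$ has measure at most $C$. Hence the Cauchy--Schwarz inequality and \eqref{eq:unfold} give $\norm W^2\le CJ$ and $\ip kW\ge J/2$. We claim that
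\begin{equation}\label{eq:EW}
 \cE(W)\le CJ .
\end{equation}
Granting this, \eqref{eq:A} yields $J/2\le\ip kW=\cE(g,W)\le C\cE(g)^{1/2}J^{1/2}$, as required.

By \eqref{eq:slab}, $\cE_{[0,\infty)}(W)\le C\norm W^2\le CJ$. Now fix an integer $a\le-1$, and let $z,z'$ lie on an unstable plaque, of any chart, with height in $[a,a+1]$. They are joined in their leaf by a path of length at most $Ce^a$. Define $H_v$ on $\Theta_v(\Omega_3)$ by $H_v(\Theta_v(p,q,s))=\norm{w_v(\cdot,q,s)}_{C^\alpha}$, and extend it by zero. Then
\begin{equation}\label{eq:holder}
 |W_v(z)-W_v(z')|\le Ce^{\alpha^2a}\big(H_v(z)+H_v(z')\big).
\end{equation}
Indeed, if both points lie in $\Theta_v(\Omega_3)$, they have the same coordinates $(q,s)$ and \eqref{eq:holder} follows from Proposition \ref{prop:charts}(i) and (iii). If only one does, the path crosses the boundary of its plaque, where $W_v$ vanishes, and we apply the first case to the crossing point.

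Let $G_v$ be whichever of the functions $|W_v|$ and $Ce^{\alpha^2a}H_v$ has the smaller norm in $L^2(\tN)$. In either case $|W_v(z)-W_v(z')|\le G_v(z)+G_v(z')$, and
\[
 \norm{G_v}_{L^2(\tN)}\le C\min\big\{\norm{w_v}_{L^2},\,e^{\alpha^2a}\norm{w_v}_u\big\}\le Ce^{\alpha^2\gamma a}[w_v].
\]
With $G=\int_{\tN}G_v^2\,dm(v)$, the Cauchy--Schwarz inequality gives $|W(z)-W(z')|^2\le C(G(z)+G(z'))$. By \eqref{eq:slab} and \eqref{eq:unfold},
\[
 \cE_{[a,a+1]}(W)\le Ce^{-2\theta a}\int_NG\,dm\le Ce^{2(\alpha^2\gamma-\theta)a}J .
\]
Since $\theta<\alpha^2\gamma$, summing over $a\le-1$ proves \eqref{eq:EW}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:poincare}}\label{sec:complete}

\begin{proof}[The proof of Theorem \ref{thm:poincare}]
Let $g=Ah$ and $k=h-g$. If $d(z,z')\le r_0/2$, then both points lie in $\Theta_v(\Omega_1)$ for every $v$ within distance $r_0/2$ of $z$. Also, the sets $\Theta_v(\Omega_3)$ have bounded diameter. Proposition \ref{prop:charts}(iii), \eqref{eq:unfold} and Lemma \ref{lem:energy}(a) therefore imply
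\[
 \cV(g)\le C\int_N\var_1(g_v)^2\,dm(v),\qquad \int_N\var_3(g_v)^2\,dm(v)\le C\cV(g).
\]
By definition $\int_N\osc_u(g_v)^2\,dm\le C\cE(g)$ and $\int_N\osc_s(h_v)^2\,dm=\cS(h)^2$. We square the inequality of Proposition \ref{prop:local}, integrate over $v$ and apply Proposition \ref{prop:remainder}, obtaining
\[
 \cV(g)\le C\eta^2\,\cV(g)+C_\eta\big(\cE(g)+\cS(h)^2\big).
\]
Since $\cV(g)<\infty$, it remains to choose $\eta$ with $C\eta^2\le1/2$.
\end{proof}

Both applications use the following consequence for the resolvent equation.

\begin{corollary}\label{cor:resolvent}
Let $\delta>0$, let $h$ lie in the domain of $X$, and put $f=\delta h-Xh$ and $g=Ah$. Then
\begin{equation}\label{eq:energy}
 \theta\,\cE(g)\le\ip fg ,
\end{equation}
and for every $u\in H^1(M)$,
\begin{equation}\label{eq:flux}
 |\ip h{XPu}|\le C\big(\cE(g)^{1/2}+\cS(h)\big)\norm{\nabla u}.
\end{equation}
\end{corollary}

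\begin{proof}
At $t=0$, \eqref{eq:lyap} reads $\ip{Xh}g=-\theta\cE(g)$. Since $\ip hg\ge0$, this gives \eqref{eq:energy}. The function $XPu$ is odd on each fibre of $\pi$, so it is orthogonal to $Pg$. By \eqref{eq:A},
\[
 \ip h{XPu}=\ip{g-Pg}{XPu}+\cE(g,XPu).
\]
Now \eqref{eq:flux} follows from Lemma \ref{lem:energy}(b) and (c), Lemma \ref{lem:ly}(a) and Theorem \ref{thm:poincare}.
\end{proof}

\section{Application to decay of correlations}\label{sec:mixing}

Write $\bar f=(\vol M)^{-1}\int f\,dm$ if $\vol M<\infty$, and $\bar f=0$ otherwise. Then
\[
 \lambda(M)=\inf\{\norm{\nabla u}^2:u\in H^1(M),\ \norm u=1,\ \bar u=0\}.
\]
Put $\lambda_*=\min\{\lambda(M),1\}$ and $\Cor_t(f_1,f_2)=\ip{U_t(f_1-\bar f_1)}{f_2}$.

\begin{theorem}\label{thm:mixing}
There are $C,c>0$, depending only on $n$, $\Lambda$ and $\kappa$, such that for all $t\ge0$ and all $f_1,f_2$ with finite $\norm\cdot_\kappa$ norm,
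\begin{equation}\label{eq:mixing}
 |\Cor_t(f_1,f_2)|\le Ce^{-c\lambda_*t}\norm{f_1}_\kappa\norm{f_2}_\kappa .
\end{equation}
Conversely, suppose that $K,a>0$ and that $|\Cor_t(f,f)|\le Ke^{-at}\norm f_\kappa^2$ for all such $f$ and all $t\ge0$. Then $\lambda(M)\ge c\,(1+K/a)^{-1}$.
\end{theorem}

The second assertion shows that the linear dependence of the rate on $\lambda_*$ in \eqref{eq:mixing} cannot be improved.

\begin{proof}
\emph{The upper bound.} We may assume that $\lambda_*>0$. Let $f=f_1-\bar f_1$, so that $\norm f_\kappa\le2\norm{f_1}_\kappa$. Put $g_t=AU_tf$ and
\[
 F(t)=\ip{U_tf}{g_t}=\norm{g_t}^2+\cE(g_t).
\]
We have $\bar g_t=0$; in finite volume this is \eqref{eq:A} with $w=1$. Hence, by Lemma \ref{lem:energy}(b),
\[
 \norm{g_t}\le\norm{g_t-\overline{Pg_t}}\le\norm{g_t-Pg_t}+\lambda(M)^{-1/2}\norm{\nabla Pg_t}\le C\lambda_*^{-1/2}\cV(g_t)^{1/2}.
\]
Theorem \ref{thm:poincare} and Lemma \ref{lem:ly}(a) now give $\lambda_*F(t)\le C\cE(g_t)+Ce^{-2\kappa t}\norm f_\kappa^2$. By \eqref{eq:lyap}, for some $c\in(0,\kappa/2]$,
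\[
 F'(t)=-2\theta\,\cE(g_t)\le-2c\lambda_*F(t)+Ce^{-2\kappa t}\norm f_\kappa^2 .
\]
Since $F(0)\le\norm f^2$, Gr\"onwall's inequality yields $F(t)\le Ce^{-2c\lambda_*t}\norm f_\kappa^2$. Finally, by \eqref{eq:A} and Lemma \ref{lem:ly}(a),
\[
 |\ip{U_tf}{f_2}|=|\ip{g_t}{f_2}+\cE(g_t,f_2)|\le CF(t)^{1/2}\norm{f_2}_\kappa .
\]

\emph{The converse.} Let $u\in H^1(M)$ satisfy $\norm u=1$ and $\bar u=0$, and put $\epsilon=\norm{\nabla u}$ and $f=Pu-\overline{Pu}$. Lemma \ref{lem:energy} gives $\norm f_\kappa\le C$ and $\norm{f-u}\le C\epsilon$. So either $\epsilon\ge c$, and there is nothing to prove, or $\norm f\ge1/2$.

For $\delta>0$ let $h=\int_0^\infty e^{-\delta t}U_tf\,dt$ and $g=Ah$. Then $\delta h-Xh=f$. We have $\cS(h)\le C$ by Lemma \ref{lem:ly}(a), and $|\ip hf|\le CK/a$ by hypothesis. By \eqref{eq:energy} and \eqref{eq:A},
\[
 \theta\,\cE(g)\le\ip hf-\cE(g,f)\le CK/a+C\cE(g)^{1/2},
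\]
so $\cE(g)\le C(1+K/a)$. Since $Xf=XPu$, \eqref{eq:flux} gives
\[
 \tfrac14\le\norm f^2=\delta\ip hf+\ip h{Xf}\le C\delta K/a+C(1+K/a)^{1/2}\epsilon .
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:finite}
If $\vol M<\infty$, then the geodesic flow is exponentially mixing for bounded H\"older observables.
\end{corollary}

\begin{proof}
It is well known that $\lambda(M)>0$, and we recall the reason. Outside a compact set, $M$ is a finite union of cusps, each a quotient of a horoball \cite{Eberlein}. On a cusp the Busemann function $b$ satisfies $|\nabla b|=1$ and $\operatorname{div}\nabla b\ge n-1$. For $u$ compactly supported there, integration by parts gives $(n-1)\norm u^2\le2\norm u\norm{\nabla u}$. By the decomposition principle \cite{DonnellyLi}, the essential spectrum of the Laplacian lies in $[(n-1)^2/4,\infty)$. Thus $0$ is an isolated simple eigenvalue.
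\end{proof}

This completes the proof of Theorem \ref{thmA}. After rescaling, a closed negatively curved manifold $M_0$ and all its covers satisfy \eqref{eq:standing} with the same $\Lambda$. Brooks proved that an infinite regular cover has $\lambda>0$ exactly when its deck group is non-amenable \cite{Brooks1}. He also proved that $\lambda$ is bounded below on a family of finite covers exactly when their Schreier graphs are expanders \cite{Brooks2}. Theorem \ref{thm:mixing} therefore has the following consequence.

\begin{corollary}
The geodesic flows of a family of finite covers of $M_0$ satisfy a bound $|\Cor_t(f_1,f_2)|\le Ke^{-at}\norm{f_1}_\kappa\norm{f_2}_\kappa$, with common constants $K,a>0$, if and only if the Schreier graphs are expanders. An infinite regular cover satisfies such a bound if and only if its deck group is non-amenable.
\end{corollary}

\section{Application to ergodicity}\label{sec:hts}

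We use two standard facts from potential theory \cite[Theorem 5.1]{Grigoryan}. If $M$ is parabolic, then compact sets have zero capacity: there are $u\in C_c^\infty(M)$, equal to $1$ on a given compact set, with $\norm{\nabla u}$ arbitrarily small. If $M$ is not parabolic, then it has a positive Green function. For $f\in C_c^\infty(M)$ the Green energy $C_f^2$ of $f$ is then finite, and the spectral theorem gives
\begin{equation}\label{eq:green}
 |\ip fu|\le C_f\norm{\nabla u}\qquad\text{for all }u\in H^1(M).
\end{equation}

\begin{theorem}\label{thm:hts}
If $M$ is parabolic, then $(N,m,\varphi_t)$ is conservative and ergodic. If $M$ is not parabolic, then almost every geodesic leaves every compact set for good in both time directions, and the flow is not ergodic.
\end{theorem}

\begin{proof}
Let $f\in C_c^\infty(M)$ be non-negative, and let $\delta>0$. The constants $C_f$ below do not depend on $\delta$.

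\emph{The non-parabolic case.} Put $h=\int_0^\infty e^{-\delta t}U_tf\,dt$ and $g=Ah$. Then $\cS(h)\le C_f$ by Lemma \ref{lem:ly}(a). Combining \eqref{eq:energy}, \eqref{eq:green}, Lemma \ref{lem:energy}(b) and Theorem \ref{thm:poincare}, we get
\[
 \theta\,\cE(g)\le\ip fg\le\norm f\norm{g-Pg}+C_f\norm{\nabla Pg}\le C_f\big(\cE(g)^{1/2}+1\big).
\]
Hence $\cE(g)$ and $\ip fg$ are at most $C_f$, and so is $\ip fh=\ip fg+\cE(g,f)$. Letting $\delta\to0$, monotone convergence gives
\[
 \int_Nf(z)\int_0^\infty f(\varphi_tz)\,dt\,dm(z)<\infty .
\]
Take $f$ equal to $1$ on larger and larger balls. It follows that almost every geodesic ray spends a finite time in each ball. Having unit speed, it eventually leaves each ball for good. The flip $z\mapsto-z$ gives the same conclusion in negative time, so the flow is completely dissipative. A completely dissipative ergodic flow is carried by a single orbit, and $m$ is not.

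\emph{Conservativity in the parabolic case.} We add absorption at rate $f$. Let
\[
 h(z)=1-\delta\int_0^\infty\exp\Big(-\delta t-\int_0^tf(\varphi_rz)\,dr\Big)dt .
\]
Integration by parts shows that $0\le h\le\min\{1,\int_0^\infty e^{-\delta t}U_tf\,dt\}$, so $h\in L^2(N)$. Differentiation along orbits shows that $h$ lies in the domain of $X$, with
\[
 \delta h-Xh=f(1-h).
\]
Moreover $|h(z)-h(z')|\le\int_0^\infty|f(\varphi_rz)-f(\varphi_rz')|\,dr$. Minkowski's inequality and Lemma \ref{lem:ly}(a) then give $\cS(h)\le\int_0^\infty\cS(U_rf)\,dr\le C_f$. Since $0\le Ah\le1$ by Lemma \ref{lem:ly}(b), \eqref{eq:energy} gives $\theta\cE(Ah)\le\int f\,dm$.

Let $u\in C_c^\infty(M)$ equal $1$ within distance $1$ of the support of $f$. Then $Pu\in C_c^\infty(M)$ equals $1$ on that support, and \eqref{eq:flux} yields
\[
 \int_Nf(1-h)\,dm=\delta\ip h{Pu}+\ip h{XPu}\le\delta\norm{Pu}_{L^1}+C_f\norm{\nabla u}.
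\]
By definition, $1-h\ge\exp(-\int_0^\infty U_rf\,dr)$. We let $\delta\to0$, and then use parabolicity to let $\norm{\nabla u}\to0$. This gives
\[
 \int_Nf(z)\exp\Big(-\int_0^\infty f(\varphi_rz)\,dr\Big)dm(z)=0 .
\]
Thus $\int_0^\infty f(\varphi_rz)\,dr=\infty$ for almost every $z$ with $f(z)>0$. Fix $x_0\in M$ and let $\ell(z)=\exp(-b\,d(x_0,\pi z))$, with $b$ so large that $\ell$ is integrable. Since $f$ was arbitrary, $\int_0^\infty U_r\ell\,dr=\infty$ almost everywhere. This is Hopf's criterion for conservativity \cite[Section 1.1]{Aaronson}.

\emph{Ergodicity in the parabolic case.} This step is Hopf's classical argument. Let $\psi$ be a compactly supported Lipschitz function on $N$. By the ratio ergodic theorem \cite[Section 2.2]{Aaronson}, the quotient
\[
 \int_0^tU_r\psi\,dr\Big/\int_0^tU_r\ell\,dr
\]
has the same limit almost everywhere as $t\to+\infty$ and as $t\to-\infty$. The limit is the conditional expectation of $\psi/\ell$ on the invariant sets, with respect to $\ell m$. Moving $z$ within its weak stable leaf changes the numerator and the denominator by a bounded amount as $t\to+\infty$. In a chart $\Theta_v$, the forward limit therefore depends only on $p$. Likewise the backward limit depends only on $q$. By Proposition \ref{prop:charts}(iii) and Fubini's theorem, the limit is almost everywhere constant in each chart, hence on the connected manifold $N$. The functions $\psi/\ell$ are dense in $L^1(\ell m)$, so the flow is ergodic.
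\end{proof}

By a theorem of Varopoulos, an infinite regular cover of a closed manifold is parabolic exactly when its deck group has a subgroup of finite index isomorphic to $\Z$ or $\Z^2$ \cite{VSC}. This completes the proof of Theorem \ref{thmB}.

Parabolicity and the positivity of $\lambda(M)$ are both preserved by bi-Lipschitz changes of metric. Such a change need not preserve the measure class of $m$ on the space of geodesics, but Theorems \ref{thm:mixing} and \ref{thm:hts} still give the following.

\begin{corollary}
Let two complete metrics on the same manifold be bi-Lipschitz equivalent, and let each satisfy our standing assumption after rescaling. If one geodesic flow is ergodic, then so is the other. The same holds for uniform exponential decay of correlations.
\end{corollary}

\appendix

\section{Proofs for Section \ref{sec:prelim}}

\subsection{The uncertainty inequality}\label{app:fup}

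Fix $v\in\tN$ and write $d=n-1$. By \eqref{eq:standing} there is a hypersurface $\Sigma$ through $v$, of uniform size and uniformly transverse to the flow, with coordinates $y\in\R^{2d}$ such that the following holds. The restriction $\vartheta$ of the contact form to $\Sigma$ is uniformly $C^2$, and $\omega=d\vartheta$ is uniformly non-degenerate. In the flow box coordinates $(y,t)\mapsto\varphi_ty$ the contact form is $dt+\vartheta$. Let $\Pi$ be the projection onto $\Sigma$ along the flow. We take $B$ so small that all points considered below lie in the flow box. The strong leaves project to two foliations of $\Sigma$, whose tangent spaces are $\alpha$-H\"older, uniformly transverse and Lagrangian for $\omega$.

The next lemma goes back to \cite{KatokBurns}; see also \cite{Liverani}.

\begin{lemma}\label{lem:area}
Let $z\in\Sigma$, and let $L^u,L^s:\R^d\to\R^{2d}$ be the derivatives at $0$ of $\Pi\circ\mathbf u_z$ and $\Pi\circ\mathbf s_z$. For small $r$ and $p,q\in[-r,r]^d$,
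\[
 \Pi[p,q]_z=z+L^up+L^sq+O(r^{1+\alpha}),\qquad \Delta_z(p,q)=\omega_z(L^sq,L^up)+O(r^{2+\alpha}).
\]
The bilinear form $\omega_z(L^sq,L^up)$ is uniformly non-degenerate.
\end{lemma}

\begin{proof}
Consider a loop through
\[
 z,\quad \mathbf s_z(q),\quad [p,q]_z,\quad \varphi_{\Delta_z(p,q)}[p,q]_z,\quad \mathbf u_z(p),
\]
made of four paths in strong leaves and one orbit segment. Within distance $O(r)$ of $z$, the projected leaves are graphs of slope $O(r^\alpha)$ over the range of $L^u$ or of $L^s$. By transversality the projected loop is a quadrilateral whose vertices lie within $O(r^{1+\alpha})$ of those of the parallelogram spanned by $L^sq$ and $L^up$. This is the first estimate. The sides can be chosen, and parametrised by $[0,1]$, so that they are $O(r^{1+\alpha})$-close in $C^1$ to the sides of the parallelogram.

The contact form vanishes on strong leaves, so its integral over the loop is $\Delta_z(p,q)$. As $dt$ is exact, this is also the integral of $\vartheta$ over the quadrilateral. Replacing $\vartheta$ by its first order Taylor polynomial at $z$ costs $O(r^3)$, and the constant term integrates to zero. Replacing the quadrilateral by the parallelogram then costs $O(r^{2+\alpha})$. Stokes' theorem gives the second estimate. The last assertion holds because the ranges of $L^u$ and $L^s$ are uniformly transverse Lagrangian subspaces.
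\end{proof}

\begin{proof}[The proof of Proposition \ref{prop:fup}]
We may assume that $|\tau|$ is large. Define $r$ by $|\tau|=r^{-2-\alpha/2}$. The map $(p,q)\mapsto\Pi[p,q]_v$ identifies $B\times B$ with a set $\mathcal R\subseteq\Sigma$. By Proposition \ref{prop:charts} this identification is bi-H\"older, and $dp\,dq$ is comparable to Lebesgue measure on $\mathcal R$.

\emph{A packing by rectangles.} Divide a neighbourhood of $\mathcal R$ into cubes of side $r^{1/2}$. Let $L_0^u,L_0^s$ be the maps of Lemma \ref{lem:area} at the centre of one cube. Fill that cube, up to a proportion $O(r^{1/2})$, with non-overlapping translates of the tile $L_0^u[-r,r]^d+L_0^s[-r,r]^d$. At the centre $z$ of each tile, H\"older continuity allows us to choose $\mathbf u_z,\mathbf s_z$ so that $L^u,L^s$ are within $O(r^{\alpha/2})$ of $L_0^u,L_0^s$. By Lemma \ref{lem:area},
\[
 \Pi[p',q']_z=z+L_0^up'+L_0^sq'+O(r^{1+\alpha/2}),\qquad p',q'\in[-r,r]^d .
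\]
If $r'=r(1-Cr^{\alpha/2})$ with $C$ large, then the \emph{rectangle}
\[
 Q_z=\{\Pi[p',q']_z:p',q'\in[-r',r']^d\}
\]
lies in the interior of the tile. By Brouwer's fixed point theorem it covers all but a proportion $O(r^{\alpha/2})$ of the tile.

Keep only the rectangles contained in $\mathcal R$. A point of $\mathcal R$ in a discarded rectangle has coordinates within $O(r^\alpha)$ of $\partial(B\times B)$. So the uncovered part of $B\times B$ has measure $O(r^{\alpha/2})$. By the Cauchy--Schwarz inequality it contributes at most $Cr^{\alpha/4}\norm a_{L^2}\norm b_{L^2}$ to the integral in \eqref{eq:fup}.

\emph{Cancellation in one rectangle.} On $Q_z$ we have two coordinate systems, $(p,q)$ and $(p',q')$. Both $p$ and $p'$ record the forward endpoint, so $p$ is a function of $p'$ alone. Similarly $q$ is a function of $q'$. The leaves $W^s(\mathbf u_v(p))$ and $W^s(\mathbf u_z(p'))$ differ by a flow time that depends only on $p'$, and likewise for the unstable leaves. Hence
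\[
 \Delta_v(p,q)=\Delta_z(p',q')+t_1(p')+t_2(q')
\]
for some functions $t_1,t_2$. By Proposition \ref{prop:charts}(iii), $\rho_v\,dp\,dq=\rho_z\,dp'\,dq'$. The diameter of $Q_z$ in the coordinates $(p,q)$ is $O(r^\alpha)$, so for some constant $j_z>0$,
\[
 dp\,dq=j_z\big(1+O(r^{\alpha^2})\big)\,dp'\,dq'\qquad\text{on }Q_z .
\]
Put $a'(p')=a(p)e^{i\tau t_1(p')}$ and $b'(q')=b(q)e^{i\tau t_2(q')}$. Since $|\tau|r^{2+\alpha}=r^{\alpha/2}$, Lemma \ref{lem:area} shows that $Q_z$ contributes
\[
 j_z\iint_{[-r',r']^{2d}}\Big(e^{i\tau\omega_z(L^sq',L^up')}+O(r^{\alpha^2}+r^{\alpha/2})\Big)a'(p')\,b'(q')\,dp'\,dq' .
\]
By Plancherel's theorem the main term is at most $Cj_z|\tau|^{-d/2}\norm{a'}_{L^2}\norm{b'}_{L^2}$. Let $|Q_z|$ be the measure of $Q_z$ and $I_z$ the $L^2(Q_z)$ norm of $a(p)b(q)$, both with respect to $dp\,dq$. These are comparable to $j_zr^{2d}$ and $j_z^{1/2}\norm{a'}_{L^2}\norm{b'}_{L^2}$. The contribution of $Q_z$ is therefore at most
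\[
 C\big((|\tau|r^2)^{-d/2}+r^{\alpha^2}+r^{\alpha/2}\big)\,|Q_z|^{1/2}I_z .
\]
The rectangles are disjoint, so $\sum_z|Q_z|^{1/2}I_z\le\norm a_{L^2}\norm b_{L^2}$. Since $|\tau|r^2=r^{-\alpha/2}$, every factor we have gained is a positive power of $r$, and hence of $|\tau|^{-1}$.
\end{proof}

\subsection{The energy at unit scale}\label{app:energy}

\begin{proof}[The proof of Lemma \ref{lem:energy}]
(a) Suppose $d(z,z')\le3r/2$. Every $z''$ within distance $r/4$ of a midpoint of $z$ and $z'$ is within distance $r$ of both. Average the inequality
\[
 |g(z)-g(z')|^2\le2|g(z)-g(z'')|^2+2|g(z'')-g(z')|^2
\]
over these $z''$, integrate, and use \eqref{eq:unfold}. This gives $\cV_{3r/2}\le C_r\cV_r$, which we iterate.

(b) By Hessian comparison, $\mathbf k$ and its first two derivatives in $x$ are bounded by $C$. In particular $\norm{Pg}\le C\norm g$. Since $\int\mathbf k(x,y)\,dy=1$, for $z\in\pi^{-1}(x)$ we have
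\begin{align*}
 Pg(x)-g(z)&=\int\mathbf k(x,\pi z')\big(g(z')-g(z)\big)\,dm(z'),\\
 \nabla Pg(x)&=\int\nabla_x\mathbf k(x,\pi z')\big(g(z')-g(z)\big)\,dm(z').
\end{align*}
Only points $z'$ at bounded distance from $z$ contribute. The claim follows from the Cauchy--Schwarz inequality and (a).

(c) Let $O(x)^2$ be the integral of $|u(y)-u(x)|^2$ over the ball of radius $3$ about $x$ in $\tM$. Using polar coordinates, whose Jacobian is bounded on this ball, we find
\[
 \cV(u)\le\norm O^2\le C\int_0^3\norm{U_tu-u}^2\,dt\le C\norm{Xu}^2\le C\norm{\nabla u}^2 .
\]
Subtracting the constant $u(x)$ as in (b), we see that the first two derivatives of $Pu$ are bounded by $CO(x)$ on the ball of radius $2$ about $x$. So on the unit ball about $z$, the function $XPu$ and its Lipschitz constant are bounded by $CO(\pi z)$. We may therefore take $G=CO\circ\pi$ in the definition of $\norm{XPu}_\kappa$. The bound on $\norm{Pu}_\kappa$ is obtained in the same way, with $|u(y)|^2$ in place of $|u(y)-u(x)|^2$.
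\end{proof}

\end{document}
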